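\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}

\title{Almost Hamiltonicity of graphs with large girth and no small cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every cyclically $5$-edge-connected cubic graph of large girth has a cycle through all but an arbitrarily small proportion of its vertices. This proves an asymptotic form of Thomassen's conjecture that cubic graphs of large cyclic connectivity are Hamiltonian. We deduce similar results for line graphs and for regular graphs of every degree. In particular, Lov\'asz's conjecture holds asymptotically for vertex-transitive graphs of large girth.
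\end{abstract}

\section{Introduction}
A graph is Hamiltonian if one of its cycles contains all of its vertices. The classical conditions for this, beginning with Dirac's theorem, require the graph to be dense. Much less is known about which conditions work for sparse graphs. The following conjecture is a central example.

\begin{conjecture}[Matthews, Sumner, \cite{MS}]\label{conj_MS}
All $4$-connected graphs with no induced $K_{1,3}$ are Hamiltonian.
\end{conjecture}

Pokrovskiy and Yang~\cite{PY} recently proved a bipartite analogue of this, in which induced biclaws are forbidden. They did so by showing that the graphs in question are nearly complete bipartite. In contrast, the hard cases of Conjecture~\ref{conj_MS} really are sparse. Call a graph \emph{cyclically $k$-edge-connected} if no two of its cycles can be separated by deleting fewer than $k$ edges. By results of Ryj\'a\v{c}ek~\cite{Ryj} and of Fleischner and Jackson~\cite{FJ}, Conjecture~\ref{conj_MS} is equivalent to the statement that every cyclically $4$-edge-connected cubic graph has a cycle touching every edge. If the graph has $n$ vertices, then such a cycle has length at least $3n/4$.

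So the underlying question is whether the absence of small cuts forces a very long cycle in a cubic graph. Thomassen proposed the following answer.

\begin{conjecture}[Thomassen, see \cite{MM}]\label{conj_T}
There is a $k$ such that every cyclically $k$-edge-connected cubic graph is Hamiltonian.
\end{conjecture}

The known bounds are far from both conjectures. Liu, Yu, and Zhang~\cite{LYZ} found cycles of length $\Omega(n^{0.8})$ in $3$-connected cubic graphs, and we know of no better published bound for any fixed cyclic connectivity. Bondy and Simonovits~\cite{BS} showed that $3$-connectivity doesn't give a linear bound. Kaiser and Vr\'ana~\cite{KV} proved Conjecture~\ref{conj_MS} for $5$-connected graphs of minimum degree at least $6$, a class which contains no line graphs of cubic graphs. Strong expanders are Hamiltonian~\cite{DMMPS}, but the graphs in Conjecture~\ref{conj_T} may be cut in half by $k$ edges.

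We prove Conjecture~\ref{conj_T} asymptotically. Apart from three Hamiltonian graphs on at most six vertices, cyclically $k$-edge-connected cubic graphs have girth at least $k$. It turns out that only the girth has to be large.

\begin{theorem}\label{thm_main}
Let $g$ be sufficiently large, and let $G$ be a cyclically $5$-edge-connected cubic graph with $n$ vertices and girth at least $g$. Then $G$ has a cycle of length at least $(1-g^{-1/16})n$. In fact, for every $2$-factor $F$ of $G$, some cycle contains all but $g^{-1/16}n$ edges of $F$.
\end{theorem}

The girth assumption is needed, since Maz\'ak~\cite{Maz} constructed cyclically $5$-edge-connected cubic graphs with circumference ratio $21/22$. Some error term is also needed, since Kochol~\cite{Koc} constructed cyclically $5$-edge-connected snarks of arbitrarily large girth, and these are not Hamiltonian.

For claw-free graphs we get the following. The line graphs below are $4$-connected, so Conjecture~\ref{conj_MS} predicts that they are Hamiltonian.

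\begin{theorem}\label{thm_line}
Let $g$ be sufficiently large, and let $H$ be a cyclically $5$-edge-connected graph with $\delta(H)\geq 3$ and girth at least $g$. Then the line graph of $H$ has a cycle of length at least $(1-3g^{-1/16})e(H)$.
\end{theorem}

Theorem~\ref{thm_main} also extends to regular graphs, with an error term which doesn't depend on the degree.

\begin{theorem}\label{thm_regular}
Let $g$ be sufficiently large and let $d\geq 3$ be arbitrary. Every cyclically $10^8d$-edge-connected $d$-regular graph with $n$ vertices and girth at least $g$ has a cycle of length at least $(1-g^{-1/17})n$.
\end{theorem}

Lov\'asz conjectured that connected vertex-transitive graphs have Hamiltonian paths. Ma and Zhao~\cite{MZ} recently found cycles of length $cn$ in all such graphs, for an absolute constant $c>0$. A connected vertex-transitive graph of degree $d\geq 3$ and girth $g\geq 5$ is cyclically $(d-2)g$-edge-connected~\cite{NS,WZ}, so Theorem~\ref{thm_regular} gives the following.

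\begin{corollary}
For sufficiently large $g$, every connected vertex-transitive graph with $n\geq 3$ vertices and girth at least $g$ has a cycle of length at least $(1-g^{-1/17})n$.
\end{corollary}

The exact conjectures all remain open, and we don't know whether $5$ can be lowered to $4$ in Theorem~\ref{thm_main}.

To prove Theorem~\ref{thm_main}, we cover most of $G$ by disjoint ``hubs''. A hub has five exits. However a cycle enters and leaves through them, it can be routed through nearly all of the hub. We then treat each hub as one vertex and apply the next theorem. A set $T$ of vertices is \emph{$k$-edge-connected} if any two of its vertices are joined by $k$ edge-disjoint paths.

\begin{theorem}\label{thm_trail}
Let $T$ be a $5$-edge-connected set of at least two vertices in a graph whose other vertices have degree at most $3$. Then some closed trail visits every vertex of $T$.
\end{theorem}

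With $18$ in place of $5$, this follows from work of DeVos, McDonald, and Pivotto~\cite{DMP} (see~\cite{KV2}). We prove Theorem~\ref{thm_trail} in Section~\ref{sec_trail}. In Section~\ref{sec_reserve} we find a very small subgraph which will be used to connect the hubs. In Section~\ref{sec_main} we build the hubs and prove Theorem~\ref{thm_main}. In Section~\ref{sec_other} we deduce Theorems~\ref{thm_line} and~\ref{thm_regular}.

Graphs may have parallel edges, and loops created by contraction are deleted. We write $d(X)$ for the number of edges leaving a vertex set $X$. If $X\neq\emptyset$ spans no cycle, then
\begin{equation}\label{eq_forest}
d(X)\geq (\delta(G)-2)|X|+2.
\end{equation}
Hence, in a cyclically $5$-edge-connected graph with minimum degree at least $3$,
\begin{equation}\label{eq_cut}
\text{every cut with at least three vertices on each side has at least five edges.}
\end{equation}
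By~\eqref{eq_forest}, the graphs in Theorems~\ref{thm_main} and~\ref{thm_regular} are bridgeless, so they have $2$-factors by theorems of Petersen and B\"abler~\cite{Bab}.

\section{Establishing closed trails}\label{sec_trail}
For a simplicial complex $\mathcal C$, let $\eta(\mathcal C)$ be its topological connectivity plus $2$. Thus $\eta(\{\emptyset\})=0$, and $\eta=\infty$ for a cone. We write $\mathcal C[S]$ for the complex of faces contained in $S$. We'll use the following topological version of Hall's theorem.

\begin{theorem}[Aharoni, Berger, \cite{AB}]\label{thm_AB}
Consider a matroid on $E$ with rank function $r$, and a simplicial complex $\mathcal C$ of subsets of $E$. If $\eta(\mathcal C[S])\geq r(E)-r(E\setminus S)$ whenever $E\setminus S$ is a flat, then some basis is a face of $\mathcal C$.
\end{theorem}

We also need a standard gluing inequality (see~\cite{Bjo}). If $\mathcal C$ is obtained from $\mathcal C_0$ by attaching a cone with a new apex over a subcomplex $\mathcal B$, then
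\begin{equation}\label{eq_glue}
\eta(\mathcal C)\geq \min(\eta(\mathcal C_0),\ \eta(\mathcal B)+1).
\end{equation}

A \emph{passage} of a closed trail through a vertex is a pair of consecutive edges by which it enters and leaves that vertex. The goal of this section is the following rooted form of Theorem~\ref{thm_trail}.

\begin{lemma}\label{lem_rooted}
Let $G$ and $T$ be as in Theorem~\ref{thm_trail}. Let $z\in T$ have degree $5$, and let $M$ consist of one or two disjoint pairs of edges at $z$. Then some closed trail visits all of $T$, and has exactly the pairs in $M$ as its passages through $z$.
\end{lemma}

To deduce Theorem~\ref{thm_trail}, join a new vertex $z$ to a vertex of $T$ by five parallel edges, apply the lemma to $T\cup\{z\}$, and delete $z$ from the trail.

Induction across minimum cuts with a prescribed root comes from work on Steiner tree packing~\cite{Lau,DMP}. The admissible choices below, and the way they are used in Claim~\ref{cl_parity}, are a rooted version of the ``quasitrees with tight complement'' of Kaiser and Vr\'ana~\cite{KV}. We find them by a different method.

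\begin{proof}[Proof of Lemma~\ref{lem_rooted}]
Take a counterexample with $|V(G)|+e(G)$ minimum, and call the vertices of $T$ \emph{terminals}. Five edge-disjoint paths from $z$ to another terminal use all the edges at $z$. So an edge whose deletion keeps $T$ $5$-edge-connected is not at $z$, and by minimality there is no such edge. In particular, no non-terminal has degree $1$ or is incident with two parallel edges. Non-terminals of degree $0$ could be deleted, and those of degree $2$ could be suppressed. Thus every non-terminal has three distinct neighbours.

\begin{claim}\label{cl_cut}
If $X\subseteq V(G)-z$ contains a terminal and $d(X)=5$, then $|X|=1$ or $X=V(G)-z$. Consequently, no two non-terminals are adjacent.
\end{claim}
\begin{proof}
Suppose that $X$ is a counterexample. Contract $X$ to a terminal $x$, and take the closed trail given by minimality. Cutting it at $x$ gives one or two pieces. Let $M'$ consist of the pairs formed by the first and last edge of each piece. Now instead contract $V(G)\setminus X$ to a terminal $z'$, and apply minimality with $z'$ and $M'$. Replacing each passage through $z'$ by the corresponding piece gives the required trail in $G$, a contradiction.

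An edge between two non-terminals can't be deleted, so it lies in a cut of size $5$ which separates terminals. Each side of this cut has at least two vertices, which we have just excluded.
\end{proof}

\begin{claim}\label{cl_twins}
No two terminals $a,b\neq z$ have three common non-terminal neighbours.
\end{claim}
\begin{proof}
Suppose that $w_1,w_2,w_3$ are such neighbours. Contract $\{a,b,w_1,w_2,w_3\}$ to a terminal, take the closed trail given by minimality, and cut it into pieces at this terminal. View the pieces as trails in $G$, noting that at most one end of a piece lies at each $w_i$.

There are two options at each $w_i$. If a piece ends at $w_i$, we extend it either to $a$ or to $b$. Otherwise, we either add $aw_ib$ as a new piece or do nothing. Switching one option changes the parity of the number of pieces running from $a$ to $b$. We can assume that $w_1$ and $w_3$ are not the ends of the same piece. Choose the option at $w_2$ arbitrarily. Choose the option at $w_1$ so that the piece through $w_1$ runs from $a$ to $b$. Finally choose the option at $w_3$ so that the number of such pieces is even. The pieces now form a connected Eulerian multigraph on $\{a,b\}$, and concatenating them gives the required trail.
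\end{proof}

Let $T_0=T-z$. A \emph{link} is the neighbourhood of a non-terminal, or the pair of ends of an edge between terminals. Links coming from different vertices or edges are regarded as different. For nonempty $X\subseteq T_0$, let $\partial(X)$ be the number of links meeting both $X$ and $T\setminus X$. Adding to $X$ the non-terminals with at least two neighbours in $X$ gives a set $X^*$ with $d(X^*)=\partial(X)$. So Claim~\ref{cl_cut} gives
\begin{equation}\label{eq_partial}
\partial(X)\geq 5,\quad\text{with equality only if $|X|=1$ or $X=T_0$.}
\end{equation}
Exactly five links contain $z$. Call a link \emph{forced} if it comes from a non-terminal whose edge to $z$ appears in $M$. There are at most four forced links. Call every other link $e$ with $|e-z|\geq 2$ \emph{free}. The sets $e-z$, for free $e$, connect $T_0$. Otherwise some $X$ would have $\partial(X)+\partial(T_0\setminus X)\leq 2\cdot 4+1$, contradicting~\eqref{eq_partial}.

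A \emph{choice} $\sigma$ assigns a pair $\sigma(e)\subseteq e-z$ to each of some free links $e$, which we call \emph{used}. Let $\sim_\sigma$ be the smallest equivalence relation on $T_0$ obeying the following rules.
\begin{itemize}
\item[(i)] If a link $e$ is not used, then all vertices of $e-z$ are equivalent.
\item[(ii)] If $e$ is used and the vertices of $\sigma(e)$ are equivalent, then all vertices of $e-z$ are equivalent.
\end{itemize}
Call $\sigma$ \emph{admissible} if $\sim_\sigma$ has just one class. The empty choice is admissible, and so is every restriction of an admissible choice.

\begin{claim}\label{cl_parity}
There is no admissible choice whose pairs form a spanning tree on $T_0$.
\end{claim}
\begin{proof}
Suppose that $\sigma$ is such a choice. Give each free link $e$ a \emph{state}, which is either empty or a pair in $e-z$. Initially this is $\sigma(e)$ if $e$ is used, and empty otherwise. Give each forced link $e$ a state consisting of one vertex of $e-z$. The states define a subgraph $J$ of $G$. It consists of the edges appearing in $M$, the path of length $1$ or $2$ corresponding to each pair, and the edge from the non-terminal of each forced link to its state. Only vertices of $T_0$ can have odd degree in $J$.

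Build $\sim_\sigma$ from singletons by merging two classes at a time, each merge being justified by applying (i) or (ii) to one link. A used link justifies at most one merge. We undo the merges in reverse order, keeping two properties: every class contains an even number of odd-degree vertices, and the states of the used links form a spanning tree. Both hold at the start.

Suppose that undoing a merge, justified by $e$, gives classes $X,X'$ which each contain an odd number of odd-degree vertices. If $e$ is not used, replace its state by the symmetric difference of that state with a pair in $e$ meeting both $X$ and $X'$. If $e$ is used, then its state is still $\sigma(e)$. Say that $\sigma(e)=ab\subseteq X$, and that the third vertex $c$ of $e$ lies in $X'$. Replace $ab$ by whichever of $ac,bc$ gives a spanning tree again. In both cases we change the parity of exactly one vertex in each of $X,X'$, as needed.

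At the end all degrees in $J$ are even. Also $J-z$ is connected and contains $T_0$. Split $z$ into one vertex for each pair in $M$. An Euler tour of the resulting graph gives the required trail, a contradiction.
\end{proof}

We'll contradict Claim~\ref{cl_parity} using Theorem~\ref{thm_AB}. Let $E$ consist of all $(e,uv)$ with $e$ free and $uv$ a pair in $e-z$. Take the graphic matroid in which $(e,uv)$ is an edge from $u$ to $v$, and let $\mathcal C$ be the complex of admissible choices. The components of a flat partition $T_0$ into some number $p$ of \emph{parts}. Call a pair \emph{crossing} if it meets two parts, and call a free link crossing if it contains a crossing pair. The complement $S$ of the flat consists of the elements with a crossing pair. We need to show that $\eta(\mathcal C[S])\geq p-1$, and can assume that $p\geq 2$.

Fix an order of the crossing links. A \emph{run} deals with them in this order, building an admissible choice $\sigma$ which starts out empty. At each moment, let $\approx$ be the smallest equivalence relation obeying (i) and (ii) for all links except the crossing links not yet dealt with. There are two ways of dealing with the next link $e$.
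\begin{itemize}
\item We may \emph{take} $e$, by assigning it a crossing pair, provided that $\sigma$ stays admissible.
\item We may \emph{skip} $e$, provided that no crossing pair $uv\subseteq e$ has $u\approx v$.
\end{itemize}

\begin{claim}\label{cl_run}
Some complete run takes at most $\eta(\mathcal C[S])$ links.
\end{claim}
\begin{proof}
At any moment of a run, let $\mathcal D$ be the complex of choices $\tau\subseteq S$ which use only links not yet dealt with, and have $\sigma\cup\tau$ admissible. We show by backwards induction that the run can be completed by taking at most $\eta(\mathcal D)$ more links. This is trivial when no links remain.

Otherwise let $e$ be the next link, and let $\mathcal D_0$ consist of the faces not using $e$. Then $\mathcal D$ is obtained from $\mathcal D_0$ by attaching a cone for each vertex $x=(e,uv)$ of $\mathcal D$. The base $\mathcal D_x\subseteq \mathcal D_0$ of this cone is the complex arising after taking $e$ with the pair $uv$. If $e$ may be skipped, then skipping gives $\mathcal D_0$, and we are done by~\eqref{eq_glue}.

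If $e$ may not be skipped, then some $x=(e,uv)\in S$ has $u\approx v$. Rule (ii) then applies to $e$ whatever is chosen later, so $\mathcal D_x=\mathcal D_0$. Attaching this cone first turns $\mathcal D_0$ into a cone. Now~\eqref{eq_glue} gives $\eta(\mathcal D)\geq 1+\min_y\eta(\mathcal D_y)$, and we take $e$ with a pair attaining the minimum.
\end{proof}

\begin{claim}\label{cl_count}
Every complete run takes at least $p-1$ links.
\end{claim}
\begin{proof}
Suppose that $t$ links are taken. The \emph{atoms} are the components of $T_0$ formed by the sets $e-z$, for non-crossing free links $e$. Let there be $s$ atoms. Each lies in one part, so $s\geq p\geq 2$. Starting from the atoms, the relation $\approx$ reaches a single class by $s-1$ merges. We apply the forced links first. When a link is skipped, we apply it before making any further merges by rule (ii). Give each link the value $2$ for each merge that it justifies, plus $3$ if it is taken. The total value is $3t+2(s-1)$.

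Every skipped link justifies at least one merge. Call it \emph{cheap} if it meets three atoms but justifies only one merge. Two of these atoms were then equivalent before the link was skipped, so they lie in the same part. We say that the link \emph{pairs} them. A cheap link pays $1/2$ to each atom that it pairs, and $1$ to its third atom. Every other link which is crossing or contains $z$ pays $1$ to each atom that it meets. Thus an atom $X$ is paid by exactly $\partial(X)$ links.

No crossing link pays more than its value. A non-forced, non-crossing link containing $z$ meets one atom, so it pays $1$. A forced link pays at most $2$, and the first forced link to meet two atoms (if there is one) has value $2$. So the total payment exceeds the total value by at most $\max(5,\ 3\cdot 2+1)=7$.

Form a graph on the atoms by joining those paired by a cheap link. It has at least $p$ components. We check that a component with $j$ atoms receives at least $2j+3$. For $j=1$ this is~\eqref{eq_partial}. In general, the link justifying the first merge involving an atom doesn't pair that atom, so it pays that atom $1$. Hence every atom receives at least $1+4\cdot\frac12=3$, which is enough for $j\geq 3$. If the component consists of atoms $X,X'$ paired by $c$ links, then it receives $\partial(X)+\partial(X')-c$, where $\partial(X),\partial(X')\geq\max(5,c+1)$. This is at least $7$ unless $c=4$ and $\partial(X)=\partial(X')=5$. In that case $X,X'$ are single terminals by~\eqref{eq_partial}, contradicting Claim~\ref{cl_twins}.

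Altogether $2s+3p\leq 3t+2(s-1)+7$. So $t\geq p-5/3$, and $t$ is an integer.
\end{proof}

Claims~\ref{cl_run} and~\ref{cl_count} give $\eta(\mathcal C[S])\geq p-1$. By Theorem~\ref{thm_AB}, some admissible choice is a basis, contradicting Claim~\ref{cl_parity}.
\end{proof}

\section{Establishing a connecting subgraph}\label{sec_reserve}
Next we show that~\eqref{eq_cut} can be preserved on a sparse set of vertices by a subgraph which is itself very small. The construction adapts the sparse certificates of Nagamochi and Ibaraki~\cite{NI}.

\begin{lemma}\label{lem_reserve}
Let $R\in\mathbb N$, and let $G$ be a cyclically $5$-edge-connected cubic graph with $n$ vertices and girth more than $2R$. Every $U\subseteq V(G)$ is contained in a subgraph $W$ with
\[|V(W)|\leq (4R+1)^5\left(|U|+n/2^R\right)\]
such that each cut of $W$ with at least three vertices of $U$ on each side has at least five edges.
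\end{lemma}
\begin{proof}
Let $N$ be a maximal set of vertices at pairwise distance more than $2R$. The balls of radius $R$ around them are disjoint, so $|N|\leq n/2^R$. Let $W_0$ be the edgeless graph on $U\cup N$.

Given $W_i$, let $G_i=G-E(W_i)$. Every vertex is within distance $2R$ of $V(W_i)$ in $G_i$. Form an auxiliary graph on $V(W_i)$ by joining vertices at distance at most $4R+1$ in $G_i$. Any two vertices of $W_i$ which are connected in $G_i$ are connected in this auxiliary graph (follow a path between them, replacing each vertex by a nearest vertex of $W_i$). Take a spanning tree in each component of the auxiliary graph. For each tree edge, add to $W_i$ a corresponding path in $G_i$ of length at most $4R+1$. The result $W_{i+1}$ has at most $(4R+1)|V(W_i)|$ vertices.

We show by induction on $i\leq 5$ that each cut of $W_i$ with at least three vertices of $U$ on each side has at least $i$ edges. Suppose that $i\leq 4$ and that such a cut of $W_{i+1}$ has at most $i$ edges. By induction these all belong to $W_i$, so none of the added paths crosses the cut. Therefore each component of $G_i$ meets $V(W_i)$ on only one side. Putting the whole component on that side gives a cut of $G$ with at most $i$ edges, contradicting~\eqref{eq_cut}. Thus $W=W_5$ works.
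\end{proof}

\section{Almost Hamiltonicity}\label{sec_main}
The hubs will come from the following theorem.

\begin{theorem}[Bollob\'as, Thomason, \cite{BT}; Koml\'os, Szemer\'edi, \cite{KS}]\label{thm_TK}
There is a constant $C$ such that every simple graph with average degree at least $Ct^2$ contains a subdivision of $K_t$.
\end{theorem}

We apply it to an auxiliary graph whose \emph{edges} are long subpaths of the $2$-factor.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $m$ be the largest integer with $4m^{15}<g$. Each vertex lies in one edge outside $F$, which we call a \emph{cross edge}. Partition the cycles of $F$ into paths with between $m^{15}$ and $2m^{15}$ vertices, called \emph{segments}. By the girth assumption, segments are induced paths, and any two are joined by at most one edge.

Let $U$ consist of three vertices from each segment. Apply Lemma~\ref{lem_reserve} with $R=\lceil 15\log_2 m\rceil$ to get $W$. As $m$ is large,
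\[|V(W)|\leq 4(4R+1)^5n/m^{15}\leq n/(2m^{14}).\]

We'll label each segment as \emph{access}, \emph{light}, or \emph{heavy}. Light segments are partitioned into paths with between $m^6$ and $2m^6$ vertices, called \emph{clusters}. Heavy segments are partitioned into paths with between $m^{10}$ and $2m^{10}$ vertices, called \emph{strands}. Fix both partitions of every segment in advance. The \emph{tips} of a strand are its first $m^9$ vertices and its last $m^9$ vertices.

A cluster is \emph{good} if it avoids $W$ and sends cross edges to at least five access segments. A strand is \emph{good} if it avoids $W$ and each of its tips sends at least $m^8/2$ cross edges to light segments.

\begin{claim}\label{cl_label}
The segments can be labelled so that at most $6n/m^4$ vertices lie in clusters which are not good, and at most $9n/m$ vertices lie outside good strands.
\end{claim}
\begin{proof}
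Independently make each segment access with probability $1/m$, light with probability $1/m$, and heavy otherwise. The cross edges from a segment go to distinct other segments. So the number sent by a cluster to access segments is binomial with mean at least $m^5$, and the number sent by a tip to light segments is binomial with mean $m^8$. By Chernoff's bound, a cluster or strand avoiding $W$ fails to be good with probability at most $m^{-4}$. The clusters and strands meeting $W$ contain at most $2m^{10}|V(W)|\leq n/m^4$ vertices. Thus the two quantities in the claim have expectations at most $2n/m^4$ and $3n/m$. Now use Markov's inequality.
\end{proof}

Fix such a labelling. A \emph{strand graph} is a graph whose vertices are good clusters and whose edges are distinct good strands. Here a strand may serve as an edge $PP'$ if one of its tips sends a cross edge to $P$ and the other sends a cross edge to $P'$. A loop or two parallel edges would give a cycle of length at most $8m^{10}$ in $G$, so strand graphs are simple.

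A path in a strand graph \emph{lifts} to a path in $G$ between any chosen vertices of its first and last clusters. The lift stays inside the clusters and strands of the path, and it runs along each strand from one tip to the other.

\begin{definition}
A \emph{hub} is a strand graph which is a subdivision of $K_7$, with branch vertices $P_1,\dots,P_7$, in which the subdivided edge $P_6P_7$ has at least $m$ times as many strands as the other twenty subdivided edges put together. The subdivided edge $P_6P_7$ is called its \emph{handle}.
\end{definition}

Let $\mathcal H$ be a maximal family of hubs, no two of which share a cluster or a strand.

\begin{claim}\label{cl_cover}
Fewer than $2n/m^{11}$ good strands lie outside the hubs in $\mathcal H$.
\end{claim}
\begin{proof}
Suppose otherwise. Call a cluster \emph{available} if it is good and lies in no hub of $\mathcal H$. A hub has fewer clusters than strands, and there are at most $n/m^{10}$ strands. So the unavailable clusters contain at most $6n/m^4+2m^6\cdot n/m^{10}=8n/m^4$ vertices. Therefore at most $32n/m^{12}$ tips send $m^8/4$ or more cross edges to unavailable clusters. This leaves a set $\mathcal A$ of at least $n/m^{11}$ good strands outside the hubs, each of whose tips sends cross edges to at least $m^8/4$ available clusters. For each strand, all these clusters are distinct.

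Select each available cluster independently with probability $4/m^8$. Form a strand graph $\Gamma$ on the selected clusters, with one edge for each strand in $\mathcal A$ whose tips both send cross edges to selected clusters. Each strand in $\mathcal A$ becomes an edge with probability at least $(1-1/e)^2>1/3$. There are at most $n/m^6$ clusters, so
\[\mathbb E\,|V(\Gamma)|\leq 4n/m^{14}\qquad\text{and}\qquad \mathbb E\,e(\Gamma)> n/(3m^{11}).\]
Hence some outcome has $e(\Gamma)>m^3|V(\Gamma)|/12$. By Theorem~\ref{thm_TK}, it contains a subdivision of $K_t$ with $t=20m+6$. Let $\mu$ be the average number of strands on its subdivided edges.

Order its branch vertices randomly as $B_1,\dots,B_t$. Put $P_i=B_i$ for $i\leq 6$, and $P_7=B_t$. Join $P_6$ to $P_7$ by the path through $B_6,B_7,\dots,B_t$, and join the other twenty pairs by their own subdivided edges. The expected numbers of strands used for these two purposes are $20m\mu$ and $20\mu$. So some order gives a hub, contradicting the maximality of $\mathcal H$.
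\end{proof}

At most $n/m^{11}$ strands lie in hubs of $\mathcal H$ but not in their handles. Together with Claims~\ref{cl_label} and~\ref{cl_cover}, this shows that the strands in the handles cover all but $9n/m+4n/m+2n/m$ vertices. A path running from tip to tip along a strand with $\ell$ vertices uses at least $\ell-2m^9$ of its edges. So a cycle containing a lift of every handle misses at most $15n/m+2n/m\leq g^{-1/16}n$ edges of $F$. It remains to find such a cycle. If $\mathcal H$ has just one hub, then we lift the subdivided triangle $P_1P_6P_7$. So assume that $|\mathcal H|\geq 2$.

For each hub, choose cross edges from $P_1,\dots,P_5$ to five distinct access segments, one from each cluster. This can be done greedily, since the clusters are good. Call these edges the \emph{exits} of the hub. Let $G^*$ be the union of $W$ and the access segments, together with a new vertex for each hub, attached by its five exits. Let $T$ be the set of new vertices. The hubs avoid $W$ and the access segments, so the edges of $G^*$ correspond to distinct edges of $G$. In particular, vertices outside $T$ have degree at most $3$.

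\begin{claim}
The set $T$ is $5$-edge-connected in $G^*$.
\end{claim}
\begin{proof}
Suppose that a cut with at most four edges separates $h,h'\in T$. One of the five exits of $h$, together with the access segment that it leads to, contains no edge of the cut. So three vertices of $U$ lie on the side of $h$. Similarly three lie on the side of $h'$. This contradicts the property of $W$ from Lemma~\ref{lem_reserve}.
\end{proof}

By Theorem~\ref{thm_trail}, $G^*$ has a closed trail visiting all of $T$. It passes through each $h\in T$ once or twice. If the first passage uses the exits at $P_i$ and $P_j$, replace it by a lift of the subdivided path $P_iP_6P_7P_j$. If a second passage uses the exits at $P_{i'}$ and $P_{j'}$, replace it by a lift of the subdivided edge $P_{i'}P_{j'}$. The indices $i,j,i',j'$ are distinct, so these lifts are disjoint. We get a closed trail in $G$ containing a lift of every handle. Since $G$ is cubic, this trail is a cycle.
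\end{proof}

\section{Other degrees}\label{sec_other}
We reduce both remaining theorems to the cubic case. For line graphs we split vertices.

\begin{proof}[Proof of Theorem~\ref{thm_line}]
Suppose that $v$ has degree at least $4$ in $H$. Call $X\subseteq V(H)-v$ \emph{tight} if $d(X)=5$ and both $X$ and its complement contain cycles. Both then have at least $g$ vertices.

We first find neighbours $u,u'$ of $v$ which don't lie in a common tight set. Pick any neighbour $u$. We can assume that it lies in a maximal tight set $X$. Some neighbour $u'$ of $v$ is outside $X$, as otherwise $d(X\cup\{v\})\leq 1$. Suppose that a tight set $Y$ contains $u$ and $u'$. The edge $uv$ joins $X\cap Y$ to the complement of $X\cup Y$, so
\[d(X\setminus Y)+d(Y\setminus X)\leq d(X)+d(Y)-2=8.\]
By~\eqref{eq_cut}, one of $X\setminus Y$, $Y\setminus X$ has at most two vertices. Hence $X\cap Y$ and the complement of $X\cup Y$ each have at least $g-2$ vertices. Now $d(X\cap Y)+d(X\cup Y)\leq 10$, together with~\eqref{eq_forest} and~\eqref{eq_cut}, shows that $X\cup Y$ is tight. This contradicts maximality.

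Replace $vu,vu'$ by $v'u,v'u',v'v$, where $v'$ is a new vertex. The minimum degree is still at least $3$, and the girth is still at least $g$. Suppose that a cut with at most four edges separates two cycles in the new graph, and let $X'$ be its side avoiding $v$. By~\eqref{eq_cut} we have $d_H(X'-v')\geq 5$. This is only possible if $v',u,u'\in X'$ and $d_H(X'-v')=5$. Then $X'-v'$ is tight by~\eqref{eq_forest}, a contradiction. So the new graph is cyclically $5$-edge-connected.

Repeating this gives a cubic graph with at most $2e(H)$ vertices. By Theorem~\ref{thm_main} it has a cycle missing at most $2g^{-1/16}e(H)$ vertices, and so touching all but $3g^{-1/16}e(H)$ edges. Contracting the new edges gives a closed trail in $H$ which touches all but $3g^{-1/16}e(H)$ edges. The edges touched by a closed trail lie on a cycle of the line graph~\cite{HNW}.
\end{proof}

For regular graphs we add a matching to a $2$-factor, so as to get a subdivision of a suitable cubic graph. Following an idea from~\cite{GJKV}, we use a rigidity matroid to keep it well connected. We need the following results.
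\begin{itemize}
\item[(A)] In the generic $5$-dimensional rigidity matroid of a $30$-connected simple graph, every $30$-connected spanning subgraph has full rank, and every basis is a $5$-connected spanning subgraph. Indeed, $30$-connected graphs are rigid in $\mathbb R^5$ by a theorem of Vill\'anyi~\cite{Vil}, and rigid graphs on at least six vertices are $5$-connected.
\item[(B)] (Frank, Tardos, \cite{FT}.) Consider a digraph on $V$ with nonnegative arc costs and a root $v$. Suppose that arc weights $x\in[0,1]$ put total weight at least $k-|V\setminus(X\cup Y)|$ on the arcs from $X$ to $Y$, whenever $X,Y$ are disjoint and nonempty with $v\in X$. Then some subgraph, costing no more than $x$ does, has $k$ internally disjoint paths from $v$ to each other vertex.
\item[(C)] If $J$ is a graph with maximum degree at most $\Delta$, then its complex of independent sets has $\eta\geq |V(J)|/(2\Delta)$ (see~\cite{AB,Mes}).
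\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm_regular}]
Let $G$ be the given graph, let $F$ be a $2$-factor of $G$, and let $a=2\cdot 10^5$. Partition the cycles of $F$ into paths with between $a$ and $2a$ vertices, called \emph{blocks}. Contracting the blocks gives a graph $Q$. By the girth assumption, $Q$ is simple and has minimum degree at least $a$.

\begin{claim}\label{cl_cheap}
For every $S\subseteq E(Q)$, some $30$-connected spanning subgraph of $Q$ has at most $|S|/(12d)$ edges in $S$.
\end{claim}
\begin{proof}
Partition $V(Q)$ into $X,Y,Z$ with $1\leq |X|\leq |Y|$ and $|Z|<30$. We show that $e_Q(X,Y)\geq da/6$. Let $\widehat X\subseteq V(G)$ be the union of the blocks in $X$. If $\widehat X$ or its complement spans no cycle, then~\eqref{eq_forest} gives
\[e_Q(X,Y)\geq (d-2)a|X|-30|X|\geq da/6.\]
Otherwise $e_Q(X,Y)\geq 10^8d-30\cdot 2ad\geq da/6$.

Replace each edge of $Q$ by two opposite arcs of weight $180/(da)$. Give them cost $1$ if the edge is in $S$, and cost $0$ otherwise. Then (B) applies with $k=30$ and any root. Apply it with $30$ different roots, and take the union of the resulting subgraphs, ignoring directions. This is $30$-connected, since deleting $29$ vertices leaves one of the roots. It has at most $30\cdot 2|S|\cdot 180/(da)\leq |S|/(12d)$ edges in $S$.
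\end{proof}

Separately, partition the cycles of $F$ into paths with between $36$ and $72$ vertices, called \emph{intervals}. Each interval meets at least $36(d-2)\geq 12d$ edges outside $F$. For each interval, take a uniform matroid of rank $1$ on copies of these edges. Form the direct sum of these matroids with the $5$-dimensional rigidity matroid of $Q$. Let $E$ be its ground set and $r$ its rank function. By (A) and Claim~\ref{cl_cheap},
\[r(E)-r(E\setminus S)\leq |S|/(12d)\qquad\text{for all }S\subseteq E.\]
Join two elements of $E$ if the corresponding edges of $G$ share a vertex. Each edge gives at most three elements, so this graph has maximum degree at most $6d$. By (C) and Theorem~\ref{thm_AB}, some basis is an independent set in it. The corresponding edges form a matching $N$ in $G$.

Let $G'=F\cup N$. It has maximum degree $3$, and has a vertex of degree $3$ in every interval. By (A), contracting the blocks in $G'$ gives a $5$-connected graph. Suppose that a cut of $G'$ with at most four edges separates two cycles. Each side has at least $g>8a$ vertices, so it contains a whole block. In the contracted graph, delete the blocks split by the cut, and the cut edges between the remaining blocks. This disconnects it by deleting at most four vertices and edges in total, a contradiction.

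Thus suppressing the vertices of degree $2$ in $G'$ gives a cyclically $5$-edge-connected cubic graph. Its edges correspond to paths of length at most $144$, so its girth is at least $g/144$. Apply Theorem~\ref{thm_main} with the $2$-factor coming from $F$. We get a cycle of $G$ which misses at most $144(g/144)^{-1/16}n\leq g^{-1/17}n$ edges of $F$.
\end{proof}

\end{document}
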